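\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbf R}
\renewcommand{\S}{\mathbf S}
\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\renewcommand{\AA}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\CCC}{\mathscr C}
\newcommand{\LLL}{\mathscr L}
\newcommand{\spp}{\mathbf X}
\newcommand{\spg}{\mathbf E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,\mathrm d}
\newcommand{\step}[2]{\medskip\noindent\textit{Step #1: #2.}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
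\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Shock profiles at infinite Mach number]{Boltzmann shock profiles for hard spheres at infinite Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely strong shock waves for the hard-sphere Boltzmann equation and show that, as Grad conjectured in 1969, they are the sum of an attenuated Dirac mass and a function. This function blows up exactly like the inverse distance to the upstream velocity. As the Mach number tends to infinity, shock profiles keep a bounded thickness and converge along subsequences to such a wave, uniformly on the line. The proof combines a priori bounds that make no use of entropy with a splitting of the downstream perturbation into a measure-valued part, which solves a dissipative equation, and a Gaussian part driven by it.
\end{abstract}

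\maketitle
\tableofcontents

\section{Introduction}

A plane shock wave in a gas of hard spheres is described, in its rest frame, by a nonnegative solution $F=F(x,v)$, with $x\in\R$ and $v\in\R^3$, of
\begin{equation}\label{eq:main}
v_1\partial_xF=Q(F,F).
\end{equation}
We shall need measures in velocity, so we write $Q(f,g)=Q^+(f,g)-\nu[f]\,g$ with
\[
\nu[f](v)=\int|v-v_*|\,f(\mathrm dv_*),\qquad
\int\varphi\,Q^+(f,g)=\iiint|v-v_*|\,\varphi(v')\d\sigma\,f(\mathrm dv_*)\,g(\mathrm dv).
\]
Here $\mathrm d\sigma$ is the uniform probability on $\S^2$, and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
The operator $Q^+$ is symmetric. Along a solution, the fluxes
\[
\Phi[F]=(j,P,E):=\int v_1\,(1,v_1,|v|^2)\,F
\]
do not depend on $x$.

Let $\e=(1,0,0)$ and $M[\rho,u,T]=\rho(2\pi T)^{-3/2}\exp(-|v-u\e|^2/2T)$. This Maxwellian has fluxes $(j,P,E)$, with $j>0$, if and only if
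\begin{equation}\label{eq:RH}
4ju^2-5Pu+E=0,\qquad \rho=j/u,\qquad T=u\,(P/j-u).
\end{equation}
After scaling, the upstream and downstream states of a shock are therefore
\[
M^-_\theta=M[1,1,\theta],\qquad
M^+_\theta=M\Big[\frac4{1+5\theta},\frac{1+5\theta}4,\frac{(1+5\theta)(3-\theta)}{16}\Big],
\]
with common fluxes $\Phi_\theta=(1,1+\theta,1+5\theta)$. The Mach number is $\sqrt{3/(5\theta)}$. It is infinite for $\theta=0$. In that case $M_0^+$ is still a Maxwellian, whereas $M_0^-:=\delta$ is the Dirac mass at $\e$.

Grad \cite{Grad} conjectured that the shock profile has a limit as $\theta\to0$, of the form $a(x)\delta+f(x,v)$ with a comparatively regular function $f$. With $w:=v-\e$, the two parts should solve
\begin{equation}\label{eq:Grad}
\left\{
\begin{aligned}
&a'=-a\int|w|f\d v,\\
&v_1\partial_xf=Q(f,f)+a\,\big(2Q^+(\delta,f)-|w|f\big).
\end{aligned}
\right.
\end{equation}
This conjecture is the subject of the paper.

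\subsection{Main result}

Let $\MM_k$ be the space of signed measures on $\R^3$ with finite weighted total variation
\[
\|f\|_k:=\int\la v\ra^k|f|,\qquad \la v\ra=(1+|v|^2)^{1/2}.
\]
We also use the weak norm $\|f\|_{\mathrm w}=\sup\{\int\varphi f:\ |\varphi|\le1,\ \operatorname{Lip}\varphi\le1\}$. For nonnegative measures with uniformly bounded moments of every order, convergence in this norm is convergence against continuous functions of polynomial growth.

A \emph{solution} on a closed interval $I$ is a family of nonnegative measures $F(x)$, invariant under rotations about $\e$ (axisymmetric), which is bounded and continuous from $I$ to every $\MM_k$ and satisfies $v_1(F(y)-F(x))=\int_x^yQ(F,F)$. A \emph{profile of temperature $\theta$} is a solution on $\R$ such that $\|F(x)-M_\theta^\pm\|_{\mathrm w}\to0$ as $x\to\pm\infty$.

\begin{theo}\label{theo:infinite}
There exists a profile of temperature $0$. Every such profile has the form
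\[
F(x)=a(x)\,\delta+f(x,v)\d v,
\]
where $a$ decreases strictly from $1$ to $0$ and $(a,f)$ solves \eqref{eq:Grad}. There are universal constants $\beta,C_k>0$ such that, after a translation in $x$, for all $k\ge0$,
\begin{equation}\label{eq:theo-decay}
\|F(x)-M_0^\pm\|_k\le C_ke^{-\beta|x|}\qquad\text{for }\pm x\ge0.
\end{equation}
Moreover, for each $x$ there is $c(x)>0$ such that, for almost every $v$,
\begin{equation}\label{eq:theo-sing}
c(x)\,\frac{\one_{|v-\e|\le1/2}}{|v-\e|}\le f(x,v)\le C_k\min\{1,e^{\beta x}\}\,\frac{\la v\ra^{-k}}{|v-\e|}.
\end{equation}
\end{theo}

\begin{theo}\label{theo:limit}
There is $\theta_0>0$ such that, for $0<\theta\le\theta_0$, profiles of temperature $\theta$ exist, and each of them satisfies, after a translation in $x$,
\begin{equation}\label{eq:theo-uniform}
\int|w|\,F(x)\le C\big(e^{\beta x}+\theta^{1/6}\big)\quad(x\le0),\qquad
\|F(x)-M_\theta^+\|_k\le C_ke^{-\beta x}\quad(x\ge0),
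\end{equation}
with universal constants. If $F_n$ are profiles of temperatures $\theta_n\to0$, translated in this way, then there is a profile $F=a\delta+f$ of temperature $0$ such that, along a subsequence, for all $r>0$ and $k\ge0$,
\begin{equation}\label{eq:theo-limit}
\sup_{x\in\R}\Big(\|F_n(x)-F(x)\|_{\mathrm w}+\big\|\one_{|w|\ge r}\big(F_n(x)-f(x)\big)\big\|_k\Big)\longrightarrow0 .
\end{equation}
\end{theo}

Two qualifications are in order. First, Grad's remainder is not smooth: by \eqref{eq:theo-sing}, it belongs to $L^p(\R^3)$ only for $p<3$. Second, we do not prove uniqueness of profiles, which is why \eqref{eq:theo-limit} involves a subsequence.

Let us place these statements among earlier results, beginning with finite Mach numbers. Weak shock profiles were constructed by Nicolaenko and Thurber \cite{NT} and by Caflisch and Nicolaenko \cite{CN}. Liu and Yu \cite{LY} proved their positivity, and M\'etivier and Zumbrun \cite{MZ} their sharp localization in velocity. Weak shocks were later obtained for the Landau equation \cite{ABN}, for non-cutoff kernels \cite{Wy} and for mixtures with soft potentials \cite{DLZ}. Pogan and Zumbrun \cite{PZ} proved exponential decay for profiles of any finite amplitude, assuming that they exist and converge in a Gaussian Hilbert space. They single out the existence and structure of strong shocks as a fundamental open problem.

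At infinite Mach number, the closest rigorous work is that of Caflisch \cite{C85}. He assumed Grad's form of the solution and solved a half-space problem near the Dirac mass, which describes the cold end of the wave. The whole wave was computed numerically by Cercignani, Frezzotti and Grosfils \cite{CFG} and by Takata, Aoki and Cercignani \cite{TAC}, who found that the remainder is singular. A formal study of long-range interactions is given in \cite{PT}. To our knowledge, Theorems~\ref{theo:infinite} and~\ref{theo:limit} contain the first construction of the infinitely strong shock and the first estimates that are uniform as the Mach number tends to infinity. Existence for $\theta>0$ is included only to make Theorem~\ref{theo:limit} unconditional.

\medskip

There are two main obstacles. The first is that $F-M_0^+$ has an atom at every $x$, so the Gaussian $L^2$ theory of the linearized operator $\LLL$ does not apply to it. We use the decomposition of Carrapatoso and Gervais \cite{CG}, which builds on \cite{BMM,GMM} and goes back to Caflisch \cite{C80}. After splitting $\LLL=\AA+\BB$, the perturbation is written as $h+g$. The part $h$ is governed by the dissipative operator $\BB$, and $g$ solves the full linearized equation in the Gaussian space with source $\AA h$. In \cite{CG}, $h$ carries a polynomial tail and evolves in time. Here it carries the singular measure, and $x$ replaces time.

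The second obstacle is that the entropy produced by the shock is of order $\log(1/\theta)$, and infinite in the limit. We bound the density without entropy, by means of the test functions $\log|v|$ and $(v_1)_\pm/(|v|+s(x))$, where the velocity scale $s(x)$ depends on the solution. This is the main new estimate.

Several other tools are borrowed. The approximation of a travelling wave by a slab problem and a degree argument follows \cite{BNS}. Measure solutions in a slab, controlled by their fluxes, appear in \cite{ACI}, and entropy flux inequalities at a boundary in \cite{BGH}. The moment inequalities are of Povzner's type \cite{Pov}. Plane integrals of the gain term are due to Carleman \cite{Car}, and the smoothing and positivity of its iterates were exploited in \cite{Abr,PW}.

Section~\ref{sec:Q} gathers the estimates on $Q$, and Section~\ref{sec:linear} treats the linearized problem. The a priori bounds and compactness are obtained in Section~\ref{sec:nonlinear}. Both theorems are proved in Section~\ref{sec:proof}.

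\subsection{Notations}

We write $A\lesssim B$ for $A\le CB$, and $t_\pm=\max\{\pm t,0\}$. Unless stated otherwise, constants depend neither on the solution, nor on the interval, nor on $\theta\in[0,1/10]$. The exponent $\beta>0$ may decrease finitely many times. For $F\ge0$ we set
\[
m_k=\int|v|^kF,\qquad \rho=m_0,\qquad n_k=\int|w|^kF,\qquad W=\int v_1|w|^2F=E-2P+j .
\]
We abbreviate $\nu=\nu[F]$, $Q^+=Q^+(F,F)$, $Q=Q(F,F)$ and $FF_*=F(\mathrm dv)F(\mathrm dv_*)$. Finally, $\ell=(|v|^2+|v_*|^2)^{1/2}$ and $v_\perp=(v_2,v_3)$.

\section{Estimates on the collision operator}\label{sec:Q}

Only the velocity variable is involved here, and all measures have finite moments of every order.

\subsection{Moment estimates}

Fix $v\ne v_*$ and let $\sigma$ be uniform on $\S^2$. For each unit vector $\omega$, the variable $v'\cdot\omega$ is uniform on an interval of length $|v-v_*|$. Furthermore
\begin{equation}\label{eq:energy}
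|v'|^2=\tfrac12\ell^2(1+bz),\qquad |v_*'|^2=\tfrac12\ell^2(1-bz),
\end{equation}
with $b=b(v,v_*)\in[0,1]$ and $z$ uniform on $[-1,1]$. We also note that
\begin{equation}\label{eq:trivial}
\|Q(f,g)\|_k\lesssim\|f\|_{k+1}\|g\|_{k+1},\qquad \|Q(F,F)\|_0\le4\rho\min\{m_1,n_1\}.
\end{equation}

\begin{lem}\label{lem:sphere}
For $k\ge1$, with constants independent of $k$,
\[
|v-v_*|\int\frac{\mathrm d\sigma}{|v_1'|^{1/2}}\lesssim\ell^{1/2},\qquad
|v-v_*|\int\frac{|v'|^{k-1/2}}{|v_1'|^{1/2}}\d\sigma\lesssim k^{-1/3}\ell^k .
\]
\end{lem}

\begin{proof}
For $\gamma\in\{1/2,3/4\}$ we have $\int|v_1'|^{-\gamma}\d\sigma\lesssim|v-v_*|^{-\gamma}$, and $|v-v_*|\le\sqrt2\,\ell$. This gives the first bound. By \eqref{eq:energy}, $\int|v'|^p\d\sigma\le4\ell^p/(p+2)$. H\"older's inequality with exponents $3$ and $3/2$ gives the second bound.
\end{proof}

\begin{lem}\label{lem:povzner}
For $F\ge0$ and $\eps>0$,
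\begin{gather}
\int|v|^4Q\le-\tfrac13\rho\,m_5+\tfrac13m_1m_4+\tfrac43m_2m_3,\label{eq:povzner}\\
\int\log(|v|+\eps)\,Q\ge\iint|v-v_*|\log\frac{\ell+\eps}{|v|+\eps}\,FF_*-C\rho\,m_1.\label{eq:log}
\end{gather}
Inequality \eqref{eq:povzner} also holds with $|w|^4$ and $n_k$ in place of $|v|^4$ and $m_k$.
\end{lem}

\begin{proof}
By \eqref{eq:energy}, $\int(|v'|^4+|v_*'|^4)\d\sigma\le\frac23\ell^4$. Hence
\[
\int|v|^4Q\le\iint|v-v_*|\big(-\tfrac13|v|^4+\tfrac23|v|^2|v_*|^2\big)FF_*,
\]
and \eqref{eq:povzner} follows from the triangle inequality. The version with $w$ follows by translation. For \eqref{eq:log}, use
$\frac{|v'|+\eps}{\ell+\eps}\ge\frac{|v'|}{\ell}\ge\big(\frac{1-|z|}2\big)^{1/2}$, whose logarithm is integrable in $z$.
\end{proof}

The next inequality expresses that particles moving almost parallel to the front produce particles that cross it.

\begin{lem}\label{lem:multiplier}
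Let $F\ge0$ be axisymmetric and $s>0$. Set $\varphi_s=\dfrac{(v_1)_+-128\,(v_1)_-}{|v|+s}$ and
\[
X_s=\int\frac{|v|^2}{|v|+s}F,\qquad Y_s=\int\frac{v_1^2}{|v|+s}F,\qquad Z_s=\int\frac{v_1^2}{(|v|+s)^2}F .
\]
Then, with $K=37\cdot128$,
\[
\int\varphi_s\,Q\le-\rho X_s+K(\rho Y_s+m_1Z_s).
\]
\end{lem}

\begin{proof}
Since $\ell\ge\max\{|v|,|v_*|\}$ and $t\mapsto t^2/(t+s)$ increases,
\begin{equation}\label{eq:X}
\rho X_s\le\iint\frac{\ell^2}{\ell+s}FF_*\le2\rho X_s .
\end{equation}
As $|v'|\le\ell$, we get $\int\frac{(v_1)_+}{|v|+s}\,Q\le\int\frac{|v|}{|v|+s}\,Q^+\le3\rho X_s$.

Next, $\int(v_1')_-\d\sigma\ge\frac18|v-v_*|-\frac12|v_1+v_{*1}|$, so that
\[
|v-v_*|\int(v_1')_-\d\sigma\ge\tfrac1{16}|v-v_*|^2-2(v_1^2+v_{*1}^2)
\ge\tfrac1{16}\ell^2-\tfrac18v_\perp\cdot v_{*\perp}-\tfrac{33}{16}(v_1^2+v_{*1}^2).
\]
Divide by $\ell+s$ and integrate. The term $v_\perp\cdot v_{*\perp}$ disappears by axisymmetry, and
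\[
\int\frac{(v_1)_-}{|v|+s}\,Q^+\ge\tfrac1{16}\rho X_s-5\rho Y_s .
\]
For the loss term, apply
\[
\frac{t\,|v_1|}{|v|+s}\le\frac1{64}\,\frac{t^2}{t+s}+16\,(t+s)\frac{v_1^2}{(|v|+s)^2}
\]
with $t=|v|$ and with $t=|v_*|$. Since $sZ_s\le Y_s$, this yields
\[
\int\frac{(v_1)_-}{|v|+s}\,\nu F\le\tfrac1{32}\rho X_s+32\rho Y_s+16\,m_1Z_s .
\]
Adding the three bounds with their coefficients proves the lemma.
\end{proof}

\subsection{Marginals of the gain term}

For $\omega\in\S^2$, let $\RR_\omega g$ be the image of $g$ under $v\mapsto v\cdot\omega$. The marginal $\RR_\omega Q^+(\delta_{v_*},\delta_v)$ is the indicator function of an interval. Also $\la v'\ra\le\la v\ra\la v_*\ra$. Therefore, for $f,g\ge0$,
\begin{equation}\label{eq:marginal}
\la v\ra^kQ^+(f,g)\le Q^+(\la\cdot\ra^kf,\la\cdot\ra^kg),\qquad
\big\|\RR_\omega\big(\la v\ra^kQ^+(f,g)\big)\big\|_{L^\infty(\R)}\le\|f\|_k\|g\|_k .
\end{equation}
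In particular, $Q^+(f,g)$ charges no plane and has no atom.

The parametrization $v'=z+((v-z)\cdot\omega)\omega$ of the collision sphere of $v$ and $z$ gives
\begin{equation}\label{eq:polar}
\int\varphi\,Q^+(\delta_z,g)=\frac1\pi\int_{\S^2}\int_\R(p-z\cdot\omega)_+\,\varphi\big(z+(p-z\cdot\omega)\omega\big)\,\RR_\omega g(\mathrm dp)\d\omega,
\end{equation}
where $\mathrm d\omega$ is surface measure. If the marginals of $g$ have densities, so does $Q^+(\delta_z,g)$, and we obtain Carleman's formula
\begin{equation}\label{eq:carleman}
Q^+(\delta_z,g)(v)=\frac{\RR_\omega g(v\cdot\omega)}{\pi|v-z|},\qquad\omega=\frac{v-z}{|v-z|}.
\end{equation}
Consequently, for $f,g\ge0$,
\begin{equation}\label{eq:coulomb}
Q^+(f,g)\le\sup_\omega\|\RR_\omega g\|_{L^\infty}\;\big(|\cdot|^{-1}*f\big).
\end{equation}

\begin{lem}\label{lem:iteration}
Let $\alpha\in\{0,1\}$, let $g_0\ge0$ be a measure, and let $b\ge0$ be a function bounded by a Gaussian. Define $g_{i+1}=b+Q^+(\alpha\delta+g_i,g_i)$. Then
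\[
g_3(v)\le C_k\la v\ra^{-k}\big(1+\alpha|w|^{-1}\big),
\]
where $C_k$ depends only on $k$, $b$ and bounds for the moments of $g_0$.
\end{lem}

\begin{proof}
All moments of the $g_i$ are bounded. By \eqref{eq:marginal}, the marginals of $\la v\ra^kg_1$ and $\la v\ra^kg_2$ are bounded. Since $|\cdot|^{-1}\in L^2+L^\infty$, \eqref{eq:marginal} and \eqref{eq:coulomb} bound $\la v\ra^kg_2$ in $(L^2+L^\infty)\cap L^1\subset L^2$. Thus $|\cdot|^{-1}*(\la\cdot\ra^kg_2)$ is bounded, and a second use of \eqref{eq:coulomb} gives the result.
\end{proof}

\section{Linear theory}\label{sec:linear}

Let $M=M_\theta^+=M[\rho,u,T]$ with $\theta\in[0,1/10]$. These parameters range over a compact set on which $0<u<\sqrt{5T/3}$. The linearized operator is
\[
\LLL=-\nu_M+\KK,\qquad\nu_M=\nu[M],\qquad\KK f=2Q^+(M,f)-\nu[f]M .
\]
By \eqref{eq:carleman}, $\KK\delta_z$ is a function $\mathsf k(\cdot,z)$.

\subsection{Estimates in the Gaussian space}

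We use the following classical facts; see \cite[Chapter~3]{Gl}. One has $\la v\ra\lesssim\nu_M\lesssim\la v\ra$. The kernel $\tilde{\mathsf k}(v,z)=M(v)^{-1/2}\mathsf k(v,z)M(z)^{1/2}$ is symmetric, and
\begin{equation}\label{eq:gradkernel}
|\tilde{\mathsf k}(v,z)|\lesssim|v-z|^{-1}e^{-c|v-z|^2},\qquad\int|\tilde{\mathsf k}(v,z)|\d v\lesssim\la z\ra^{-1}.
\end{equation}
Let $\Pi$ be the orthogonal projection of $L^2(M^{-1}\mathrm dv)$ onto $\operatorname{span}\{M,v_iM,|v|^2M\}$. In that space
\begin{equation}\label{eq:gap}
-\la\LLL g,g\ra\gtrsim\|g-\Pi g\|^2 .
\end{equation}
Finally, for any Maxwellian $M[\rho,u,T]$, the eigenvalues of $\Pi v_1\Pi$ on the range of $\Pi$ are the Euler characteristic speeds
\begin{equation}\label{eq:speeds}
u\ \text{(three times)},\qquad u\pm\sqrt{5T/3}.
\end{equation}
We put $\spg=L^2(\R\times\R^3;M^{-1}\mathrm dx\,\mathrm dv)$.

\subsection{Estimates in spaces of measures}

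For an integer $k\ge3$, to be fixed below, define
\[
\|S\|_*=\int\la v\ra^{k-1/2}|v_1|^{-1/2}|S| .
\]
Let $\spp$ and $\spp_*$ be the $L^2(\R_x)$ spaces built on $\|\cdot\|_k$ and $\|\cdot\|_*$. Let $\TT$ be the inverse of $v_1\partial_x+\nu_M$:
\[
\TT S(x)=\int_{(x-y)v_1>0}|v_1|^{-1}e^{-\nu_M|x-y|/|v_1|}S(y)\d y .
\]
Its kernel is at most $C(\la v\ra|v_1||x-y|)^{-1/2}e^{-c|x-y|}$, and has integral $1/\nu_M$. Young's inequality gives
\begin{equation}\label{eq:T}
\|\TT S\|_{\spp}\le C_\TT\|S\|_{\spp_*},\qquad\|\nu_M\TT S\|_{\spg}\le\|S\|_{\spg},
\end{equation}
with $C_\TT$ independent of $k$. Since $\la v\ra^{k-1/2}\le2|v|^{k-1/2}+C_k$, Lemma~\ref{lem:sphere} gives
\begin{equation}\label{eq:Qstar}
\|Q^+(\delta_{v_*},\delta_v)\|_*\le Ck^{-1/3}\ell^k+C_k\ell^{1/2},\qquad\|Q^+(f,g)\|_*\le C_k\|f\|_k\|g\|_k .
\end{equation}

\begin{lem}\label{lem:splitting}
For $k$ large enough, one can write $\KK=\AA+\KK_1$, where $\AA$ has a bounded, compactly supported kernel and $\TT\KK_1$ has norm at most $1/2$ both on $\spp$ and on $\spg$.
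\end{lem}

\begin{proof}
Let $\AA$ have the kernel $\mathsf k(v,z)\one_{|z|\le R}\one_{1/R'\le|v-z|\le R'}$. By \eqref{eq:Qstar},
\[
\limsup_{|z|\to\infty}\ \la z\ra^{-k}\|\mathsf k(\cdot,z)\|_*\le Ck^{-1/3},
\]
uniformly in $\theta$. We fix $k$, and then $R$, so large that $\|\KK_1\delta_z\|_*\le\la z\ra^k/(2C_\TT)$ for $|z|>R$. For $|z|\le R$, \eqref{eq:gradkernel} gives $|\mathsf k(v,z)|\le C_R|v-z|^{-1}e^{-c|v-z|^2}$, so the same inequality holds when $R'$ is large. This proves the bound on $\spp$.

By \eqref{eq:gradkernel} and Schur's test, the norm of $\KK_1$ on $\spg$ is at most $CR^{-1/2}+o(1)$ as $R'\to\infty$. Enlarging $R$, and then $R'$, proves the bound on $\spg$.
\end{proof}

This value of $k$ is now fixed in $\spp$ and $\spp_*$, and we set $\BB=\LLL-\AA=-\nu_M+\KK_1$.

\begin{prop}\label{prop:linear}
Let $\phi\in\spp$ and $S\in\spp_*$ satisfy $v_1\partial_x\phi=\LLL\phi+S$, in the sense that $\phi=\TT(\KK\phi+S)$. Assume that $\int v_1(1,v,|v|^2)\phi(x)=0$ for almost every $x$. Then $\|\phi\|_{\spp}\lesssim\|S\|_{\spp_*}$.
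\end{prop}

\begin{proof}
We have $\phi=h+g$ with
\[
h=\sum_{n\ge0}(\TT\KK_1)^n\TT S,\qquad g=\sum_{n\ge0}(\TT\KK_1)^n\TT\AA\phi .
\]
These solve the system
\begin{equation}\label{eq:system}
v_1\partial_xh=\BB h+S,\qquad v_1\partial_xg=\LLL g+\AA h .
\end{equation}
By Lemma~\ref{lem:splitting}, $\|h\|_{\spp}\lesssim\|S\|_{\spp_*}$. The operator $\AA$ is bounded from $\spp$ to $\spg$, so the series for $g$ also converges in $\spg$. By \eqref{eq:T}, $\nu_Mg$ and $v_1\partial_xg$ belong to $\spg$. We may thus take the scalar product of the second equation with $g$. The transport term vanishes, and \eqref{eq:gap} gives
\[
\|g-\Pi g\|_{\spg}^2\lesssim\|h\|_{\spp}\|g\|_{\spg}.
\]
The fluxes of $\Pi g$ are opposite to those of $(g-\Pi g)+h$. Since none of the speeds \eqref{eq:speeds} vanishes, $\|\Pi g\|_{\spg}\lesssim\|g-\Pi g\|_{\spg}+\|h\|_{\spp}$. Hence $\|g\|_{\spp}\lesssim\|g\|_{\spg}\lesssim\|h\|_{\spp}$.
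\end{proof}

\section{Nonlinear estimates}\label{sec:nonlinear}

Fix $\Lambda$ such that $\Lambda\int_{v_1<0}v_1^2M_0^+>2$. A solution on $I$ is called \emph{admissible} if $\Phi\in[1/2,2]^3$ and one of the following holds:
\begin{itemize}
\item $I=\R$;
\item $I=[x_-,x_+]$, $\min_I\rho\le3$, and for some $\theta\in[0,1/10]$ and $\lambda\in[0,\Lambda]$,
\begin{equation}\label{eq:inflow}
F(x_-)=M_\theta^-\ \text{ on }\{v_1>0\},\qquad F(x_+)=M_\theta^-+\lambda M_0^+\ \text{ on }\{v_1<0\}.
\end{equation}
\end{itemize}
By Cauchy--Schwarz and axisymmetry, such a solution satisfies
\begin{equation}\label{eq:basic}
\rho\ge j^2/P\ge1/8,\qquad j/\rho\le4,\qquad\nu(x,v)\ge|\rho v-j\e| .
\end{equation}
On the plane $\{v_1=0\}$ the equation reduces to $\nu F=0$, so $F$ does not charge this plane. Off the plane we can integrate the equation. For $x\in J=[x_1,x_2]\subset I$,
\begin{equation}\label{eq:duhamel}
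F(x)=b_J(x)+\int_J\Gamma(x,y,v)\,Q^+(y)\d y,\qquad
\Gamma=\frac{\one_{(x-y)v_1>0}}{|v_1|}\exp\Big(-\frac1{v_1}\int_y^x\nu\Big),
\end{equation}
where
\[
b_J(x)=\one_{v_1>0}\,e^{-\frac1{v_1}\int_{x_1}^x\nu}F(x_1)+\one_{v_1<0}\,e^{-\frac1{v_1}\int_{x_2}^x\nu}F(x_2).
\]

\subsection{A priori bounds without entropy}

\begin{prop}\label{prop:apriori}
There are universal constants $C_k$ such that every admissible solution satisfies $\sup_I\|F(x)\|_k\le C_k$ for all $k\ge0$.
\end{prop}

\begin{proof}
All suprema below are finite by the definition of a solution. We use two distances,
\[
\tau=\tau(x,y)=\Big|\int_x^y\rho\Big|,\qquad\varsigma=\varsigma(x,y)=\Big|\int_x^ym_1\Big| .
\]

\step{1}{Grazing and fast particles}
Let $\Sigma_\eta=\{|v_1|\le\eta|v|\}$ for $0<\eta\le1/2$, and $\Sigma_1=\{|v|\ge8\}$. On these sets \eqref{eq:basic} gives $\nu\ge\rho|v|/2$. As $\nu\ge m_1-\rho|v|$, we also have $\nu\ge m_1/3$, and hence $\nu\ge\rho|v|/4+m_1/6$. Using $t^{1/2}e^{-t/2}\le1$, we find on $\Sigma_\eta$, for $\eta\in(0,1/2]\cup\{1\}$,
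\[
\Gamma(x,y,v)\le2\,(\tau|v||v_1|)^{-1/2}\,e^{-\tau/(8\eta)}\,e^{-\varsigma/(6|v|)} .
\]
Since $|v'|\le\ell$, Lemma~\ref{lem:sphere} yields, for $k\ge1$,
\begin{equation}\label{eq:kernel}
\int_{\Sigma_\eta}|v|^k\,\Gamma(x,y,v)\,Q^+(y)\lesssim k^{-1/3}\tau^{-1/2}e^{-\tau/(8\eta)}\iint\ell^ke^{-\varsigma/(6\ell)}FF_*(y).
\end{equation}

\step{2}{Moments of order $k\ge2$}
Use \eqref{eq:duhamel} on $I$. If $I=\R$, the boundary term on $\Sigma_\eta$ tends to zero as $J$ increases to $\R$. Integrating \eqref{eq:kernel} in $y$, with $|\mathrm d\tau|=\rho\d y$, we get
\begin{equation}\label{eq:sup}
\int_{\Sigma_\eta}|v|^kF(x)\le C_k+C\eta^{1/2}k^{-1/3}\sup_I\frac1\rho\iint\ell^kFF_* .
\end{equation}
For $k=2$ this gives $m_2\le P/\eta^2+C+C\eta^{1/2}\sup m_2$. Taking $\eta$ small, we obtain $m_2\lesssim1$, and then $m_1\lesssim\rho^{1/2}\lesssim\rho$. For integers $k\ge3$, the binomial formula and interpolation give
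\begin{equation}\label{eq:binomial}
\frac1\rho\iint\ell^kFF_*\le2m_k+C_k\frac{m_1}\rho m_{k-1}\le3m_k+C_k .
\end{equation}
So \eqref{eq:sup} with $\eta=1$ bounds $m_k$ for all large $k$, and hence for all $k\ge2$.

For $\alpha>0$ we have $1/2\le E\le\alpha m_2+F(\{|v_1|\ge\alpha\})^{1/4}m_4^{3/4}$. There is therefore a universal $\alpha>0$ such that, at every $x$,
\begin{equation}\label{eq:hot}
F(\{|v_1|\ge\alpha\})\gtrsim1,\qquad m_5\gtrsim1,\qquad\nu\gtrsim1\ \text{ on }\{|v_1|\le\alpha/2\}.
\end{equation}
It remains to bound $\rho$, that is, to exclude dense layers of slow particles.

\step{3}{Dense layers have bounded mass}
By \eqref{eq:povzner} and Step~2, there is a universal $R_*\ge4$ such that, wherever $\rho\ge R_*$,
\[
\frac{\mathrm d}{\mathrm dx}\int v_1|v|^4F\le-c\rho,\qquad(2m_2/\rho)^{1/2}\le\alpha/2 .
\]
Let $J$ be the closure of a connected component of $\{\rho>R_*\}$. Since $|\int v_1|v|^4F|\le m_5$,
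\begin{equation}\label{eq:layer}
|J|\le\int_J\rho\lesssim1 .
\end{equation}
Write $J=[x_1,x_2]$. At each end, either $\rho=R_*$ or the incoming data are given by \eqref{eq:inflow}. In both cases the incoming measure is bounded in $\MM_2$. Moreover $\rho=R_*$ at one end at least, which we call $x_0$.

\step{4}{The first moment}
Let $N=\int|v_1|F$, and fix $x\in J$ and $\eps>0$. For $y\in J$, $y\ge x$, put
\[
s(y)=\eps+K\varsigma(x,y),\qquad\NN(y)=\int v_1\varphi_{s(y)}F(y).
\]
Then $0\le Y_s\le\NN\le128N$. Since $s'=Km_1$, Lemma~\ref{lem:multiplier} gives
\[
\NN'\le\int\varphi_sQ-Km_1Z_s\le-\rho X_s+K\rho\,\NN .
\]
We multiply by $e^{-K\tau}$, integrate, and let $\eps\to0$. The symmetry $(x,v_1)\mapsto(-x,-v_1)$ gives the same estimate for $y\le x$. Thus
\begin{equation}\label{eq:morawetz}
\int_Je^{-K\tau(x,y)}\,X_{K\varsigma(x,y)}(y)\,\rho(y)\d y\lesssim N(x).
\end{equation}

Now use \eqref{eq:duhamel} on $J$ and \eqref{eq:kernel} with $k=1$ and $\eta=1/(8K)$. Outside $\Sigma_\eta$ we have $|v|\lesssim|v_1|$. Since $e^{-\varsigma/(6\ell)}\lesssim\ell/(\ell+K\varsigma)$, \eqref{eq:X} leads to
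\[
m_1(x)\lesssim1+N(x)+\int_J\tau^{-1/2}e^{-K\tau}X_{K\varsigma}\,\rho\d y .
\]
Let $\kappa\ge1$. We use \eqref{eq:morawetz} where $\tau\ge1/\kappa$, and $X_s\le m_1$ elsewhere:
\[
m_1(x)\lesssim1+\kappa^{1/2}N(x)+\int_{J\cap\{\tau\le1/\kappa\}}\tau^{-1/2}m_1\rho\d y .
\]
Set $\mathfrak m=\sup_Je^{-\kappa\tau(x_0,\cdot)}m_1$. We have $N(x_0)\le(R_*P)^{1/2}$, and $|N'|\le4\rho m_1$ by \eqref{eq:trivial}. Hence $e^{-\kappa\tau(x_0,x)}N(x)\le C+4\mathfrak m/\kappa$, and
\[
\mathfrak m\lesssim\kappa^{1/2}+\kappa^{-1/2}\mathfrak m .
\]
Choosing $\kappa$ large and using \eqref{eq:layer}, we conclude that $m_1\lesssim1$ on $J$.

\step{5}{A substitute for the entropy production}
Let $\bar\rho=\max_J\rho$ and $\eps=\bar\rho^{-1/2}$. The integrand in \eqref{eq:log} is nonnegative. We keep only $|v_{*1}|\ge\alpha$ and $|v|\le(2m_2/\rho)^{1/2}$; the latter set has mass at least $\rho/2$. By \eqref{eq:hot} and Step~4, on $J$,
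\[
\frac{\mathrm d}{\mathrm dx}\int v_1\log(|v|+\eps)F\ge c\rho\log\rho-C\rho .
\]
Integrate over $J$. At both ends, the outgoing particles contribute at most $m_2$, because $|v_1|\log(|v|+\eps)\le|v|^2$. The incoming ones contribute a bounded amount, because $|v_1||\log(|v|+\eps)|\le\la v\ra^2$. With \eqref{eq:layer},
\begin{equation}\label{eq:LlogL}
\int_J\rho\log\rho\lesssim1 .
\end{equation}

\step{6}{The density}
The set $\{|v_1|\ge\alpha/2\}$ has mass at most $4P/\alpha^2$. On its complement, $\Gamma\lesssim(|v_1||x-y|)^{-1/2}$ by \eqref{eq:hot}. Lemma~\ref{lem:sphere} gives $\int|v_1|^{-1/2}Q^+\lesssim\rho\,m_{1/2}\le\rho^{3/2}m_1^{1/2}$. Therefore, for $x\in J$,
\[
\rho(x)\lesssim1+\int_J|x-y|^{-1/2}\rho(y)^{3/2}\d y .
\]
Let $R\ge R_*$ and $t>0$. The set $\{\rho\le R\}$ contributes $O(R^{3/2})$, and the set $\{|x-y|\le t\}$ contributes $O(t^{1/2}\bar\rho^{3/2})$. By \eqref{eq:LlogL}, the rest contributes $O(t^{-1/2}\bar\rho^{1/2}/\log R)$. With $t=1/(\bar\rho\log R)$ we find
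\[
\bar\rho\lesssim R^{3/2}+(\log R)^{-1/2}\bar\rho .
\]
A large universal $R$ gives $\bar\rho\lesssim1$.
\end{proof}

\subsection{Compactness}

\begin{lem}\label{lem:basic}
There is $r_0\in(0,1/2)$ such that every admissible solution satisfies:
\begin{enumerate}
\item[(a)] $\nu\gtrsim\la v\ra$ on $\Sigma_0:=\{v_1\le r_0\}\cup\{|v|\ge8\}$;
\item[(b)] $\|\one_{|v_1|\le r}F(x)\|_k\le C_kr$ for $r\le r_0$, and $\|F(x)-F(y)\|_k\le C_k|x-y|^{1/2}$;
\item[(c)] $\nu\gtrsim(jE-P^2)^2\la v\ra$, and if $\Phi=\Phi_0$ then $\nu\gtrsim\min\{1,|w|^2+n_1^2\}\la v\ra$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from \eqref{eq:basic} and the bound on $\rho$.

For $|v_1|\le r_0$ we then have $\Gamma\le|v_1|^{-1}e^{-c|x-y|/|v_1|}$. This majorant depends on $v$ only through $v_1$, and its integral in $y$ is bounded. The first bound in (b) follows from \eqref{eq:duhamel} and \eqref{eq:marginal}, since the data \eqref{eq:inflow} satisfy it. The equation gives $\|\one_{|v_1|>r}(F(x)-F(y))\|_k\le C_k|x-y|/r$, and we optimize in $r$.

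For (c) we may assume $|v|\le8$. Then $|v_\perp|\le8\nu\lesssim\nu^{1/2}$, and
\[
\big|\Phi-\rho v_1(1,v_1,|v|^2)\big|\lesssim\int|v-v_*|\la v_*\ra^2F(\mathrm dv_*)\lesssim\nu^{1/2}.
\]
Hence $|jE-P^2|+|P-jv_1|\lesssim\nu^{1/2}$. If $\Phi=\Phi_0$, this gives $|w|\lesssim\nu^{1/2}$ and $n_1\le\nu+\rho|w|\lesssim\nu^{1/2}$.
\end{proof}

\begin{prop}\label{prop:compact}
Let $F_n$ be admissible solutions on intervals that exhaust $\R$. A subsequence converges in $\|\cdot\|_{\mathrm w}$, locally uniformly in $x$, to an admissible solution $F$ on $\R$.

Assume that $\nu[F]$ has a positive lower bound on $\R\times\{|w|\ge r\}$ for every $r>0$. Then $\|\one_{|w|\ge r}(F_n-F)\|_k\to0$ locally uniformly in $x$, for all $r>0$ and $k$. If in addition $F(x)$ has no atom at $\e$, then $\|F_n(x)-F(x)\|_k\to0$.
\end{prop}

\begin{proof}
The first statement follows from Proposition~\ref{prop:apriori}, Lemma~\ref{lem:basic}(b) and Ascoli's theorem. Note that $\nu[F_n]\to\nu[F]$ locally uniformly.

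Let $\chi$ be continuous with compact support in $\{v_1\ne0,\ w\ne0\}$, and let $\Gamma$ be the kernel associated with $F$. By \eqref{eq:duhamel} on $[x-T,x+T]$,
\begin{equation}\label{eq:difference}
\chi\,(F_n-F)(x)=\int_{x-T}^{x+T}\chi\,\Gamma(x,y,\cdot)\big(Q^+(F_n,F_n)-Q^+(F,F)\big)(y)\d y+\mathcal E_{n,T},
\end{equation}
where $\limsup_n\|\mathcal E_{n,T}\|_0\to0$ as $T\to\infty$. We shall use twice that weak convergence, with bounded moments, implies norm convergence of the integrals of any continuous Banach-valued function of polynomial growth.

\step{1}{Convergence of the marginals}
For $\psi\in C_c(\R^3)$, the density of $\RR_\omega(\psi Q^+(\delta_{v_*},\delta_v))$ at $p$ is the mean of $\psi$ over the circle $\{v'\cdot\omega=p\}$ of the collision sphere, or $0$ if that set is empty. It depends continuously on $(v,v_*)$ in $L^1(\R)$. By \eqref{eq:difference}, $\RR_\omega(\chi(F_n-F)(x))\to0$ in total variation, for each $x$ and $\omega$. In the same way, \eqref{eq:duhamel} shows that $\RR_\omega(\chi F(x))\in L^1(\R)$.

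By Lemma~\ref{lem:basic}(b) and the moment bounds, both facts extend to a continuous cut-off $0\le\chi_r\le1$ equal to $0$ for $|w|\le r/2$ and to $1$ for $|w|\ge r$.

\step{2}{Convergence of the gain terms}
Fix $y$ and let $g_n=\chi_rF_n(y)$, $g=\chi_rF(y)$. The measure $Q^+(F_n-g_n,F_n-g_n)$ is supported in $\{|w|\le\sqrt2\,r\}$. Hence, on $\{|w|>2r\}$,
\[
Q^+(F_n,F_n)=Q^+(2F_n-g_n,g_n-g)+Q^+(2F_n-g_n,g).
\]
The first term tends to $0$ in $\MM_0$, by \eqref{eq:polar}, Step~1 and dominated convergence in $\omega$. By \eqref{eq:polar} and the continuity of translations in $L^1$, the map $z\mapsto Q^+(\delta_z,g)\in L^1(\R^3)$ is continuous. So the second term tends to $Q^+(2F-g,g)$ in $L^1$.

Since $r$ is arbitrary, \eqref{eq:difference} now gives $\|\chi(F_n-F)(x)\|_0\to0$. The moment bounds and Lemma~\ref{lem:basic}(b) yield the second statement. The third follows because $\limsup_nF_n(x)(\{|w|\le r\})\le F(x)(\{|w|\le r\})$.
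\end{proof}

\subsection{Pointwise bounds}

To apply Lemma~\ref{lem:iteration} we need a majorant of $F$ that does not depend on $x$.

\begin{lem}\label{lem:majorant}
Let $F$ be admissible and let $J\subset I$ be a compact interval of length at most $1$. There is a measure $V_J\ge0$ such that $|F(x)-F(y)|\le V_J$ for $x,y\in J$, and $\|V_J\|_k\le C_k\sup_J\|Q\|_k$ for $k\ge1$.
\end{lem}

\begin{proof}
Let $J=[x_1,x_2]$, $J_t=[x_1,x_2-t]$, $F_t=F(\cdot+t)$, $D=F_t-F$ and $q=\sup_J\|Q\|_k$. On $J_t$ we have $\|v_1D\|_k\le tq$ and
\[
v_1\partial_xD+\nu D=Q^+(F+F_t,D)-\nu[D]F_t .
\]
Let $r\le r_0$. By \eqref{eq:marginal} and Lemma~\ref{lem:basic}(b), the restriction of the right-hand side to $\{|v_1|\le r\}$ has $\MM_k$ norm at most $C_kr\|D\|_k$. On that set $\nu\gtrsim1$. Duhamel's formula, integrated in $x$, gives
\[
\int_{J_t}\|\one_{|v_1|\le r}D\|_k\d x\le C\sup_{J_t}\|v_1D\|_k+C_kr\int_{J_t}\|D\|_k\d x .
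\]
Also $\|\one_{|v_1|>r}D\|_k\le tq/r$. Taking $r=r(k)$ small, we see that $V^t=t^{-1}\int_{J_t}|D|\d x$ satisfies $\|V^t\|_k\le C_kq$. For $x,y\in J_t$,
\[
\Big|\frac1t\int_y^{y+t}F-\frac1t\int_x^{x+t}F\Big|=\Big|\frac1t\int_x^yD\Big|\le V^t .
\]
Any weak limit of $V^t$ as $t\to0$ has the required properties.
\end{proof}

\begin{prop}\label{prop:regular}
Let $F$ be admissible, with $\nu\ge\nu_0\la v\ra$ for some $\nu_0>0$. If $I$ is compact, assume $\theta>0$ in \eqref{eq:inflow}. Then:
\begin{enumerate}
\item[(a)] $F$ is a function and $F\le C\la v\ra^{-k}$, with $C$ depending only on $k$, $\nu_0$ and $\theta$;
\item[(b)] $H[F]=\int v_1(F\log F-F)\d v$ is nonincreasing in $x$, and it is constant only if $F$ is a Maxwellian independent of $x$;
\item[(c)] if $I=\R$ and $x_n\to\pm\infty$, a subsequence of $F(x_n)$ converges in $\MM_0$ to a Maxwellian $M$ with fluxes $\Phi[F]$, and $H[F(x_n)]\to H[M]$.
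\end{enumerate}
\end{prop}

\begin{proof}
(a) By Lemma~\ref{lem:majorant}, on $I\cap[n,n+1]$ we have $F\le F_n^*$, for measures $F_n^*$ with uniformly bounded moments. Fix $x_0\in I$ and let $g_0=\sum_n\la n-x_0\ra^{-2}F_n^*$. Then $F(x)\lesssim\la x-x_0\ra^2g_0$.

Define $g_i$ as in Lemma~\ref{lem:iteration} with $\alpha=0$. Take $b=M_\theta^-+\Lambda M_0^+$ if $I$ is compact, and $b=0$ otherwise. We have $\int\Gamma(x,y,v)\la x-y\ra^{16}\d y\le C$. So \eqref{eq:duhamel} on $I$ gives successively
\[
F(x)\le C\la x-x_0\ra^{2^{i+1}}g_i,\qquad i=1,2,3.
\]
Take $x=x_0$ and apply Lemma~\ref{lem:iteration}.

(b) Multiply the equation by $\log\max\{F,\eps\}$ and integrate over $[x,y]\times\R^3$. By (a), the flux terms and the loss term converge as $\eps\to0$. By monotone convergence, $Q^+\log F$ is then integrable. The usual symmetrization is thus justified, and
\[
H[F(x)]-H[F(y)]=\frac14\int_x^y\!\iiint|v-v_*|\,(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}\ \ge0,
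\]
with $F'=F(v')$ and so on. If the right-hand side vanishes, $F$ is a local Maxwellian on $[x,y]$. Then $Q=0$, so $F$ does not depend on position there.

(c) By (a) and Proposition~\ref{prop:compact}, a subsequence of $F(\cdot+x_n)$ converges in $\MM_0$ at each point. Under the bound (a), $H$ is continuous for this convergence. As $H[F]$ is monotone and bounded, the limit has constant $H$, and (b) applies to it.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

A profile of temperature $\theta\le1/10$ has fluxes $\Phi_\theta$. It is therefore admissible, and $W=3\theta$. We first describe admissible solutions on $\R$ at their two ends. We then construct profiles, study the singularity, and pass to the limit.

\subsection{The cold end}

\begin{lem}\label{lem:cold}
There are $\eps_0\in(0,1)$ and $\beta>0$ with the following property. If $F$ is admissible on $\R$ and $n_1\le\eps_0$ on a half-line $J$ with end point $0$, then
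\[
n_1(x)\lesssim W_+^{1/6}+e^{-\beta|x|}\qquad\text{for }x\in J .
\]
\end{lem}

\begin{proof}
Since $v_1=1+w_1$, we have $n_2\le W+n_3\le W+\frac23n_2+\frac13n_5$. Hence $n_2$, and then $n_3$ and $n_4$, are at most $\tilde n:=n_5+3W_+$. The flux $A=\int v_1|w|^4F$ satisfies $|A|\le2\tilde n$. Also $n_2\lesssim n_1^{1/2}$. So for $\eps_0$ small, Lemma~\ref{lem:povzner} gives on $J$
\[
A'\le-\tfrac1{24}n_5+\big(\tfrac13n_1+\tfrac43n_2\big)\tilde n\le-\tfrac1{48}\tilde n+W_+ .
\]
Multiply by $e^{-\gamma|x-y|}$ with $\gamma=1/200$, and integrate by parts in $y$:
\[
\int_Je^{-\gamma|x-y|}\,\tilde n(y)\d y\lesssim W_++e^{-\gamma|x|}.
\]
The function $n_2$ is bounded and $\frac12$-H\"older, so the left-hand side is at least $c\,n_2(x)^3$. Finally $n_1\lesssim n_2^{1/2}$.
\end{proof}

We record a consequence of \eqref{eq:duhamel}. If an admissible solution does not charge $\{v_1<0\}$ at $x_0$, it does not charge this set at any $x\ge x_0$. By the definition of $W$,
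\begin{equation}\label{eq:rigid}
W=0\ \text{ and }\ F(x_0)(\{v_1<0\})=0\quad\Longrightarrow\quad F(x)=j\delta\ \text{ for }x\ge x_0 .
\end{equation}

\begin{lem}\label{lem:atom}
Let $F$ be a solution on $\R$ with fluxes $\Phi_0$, and let $a(x)=F(x)(\{\e\})$. Then $a'=-n_1a$. Moreover:
\begin{enumerate}
\item[(a)] if $n_1$ is integrable near $-\infty$, then $\|F(x)-\delta\|_0\lesssim n_1(x)+\int_{-\infty}^xn_1$, which tends to $0$ at $-\infty$; the same holds at $+\infty$;
\item[(b)] if $n_1$ vanishes at some point, or if $n_1\le\eps_0$ on $[0,\infty)$, then $F\equiv\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
The equation for $a$ holds because $Q^+$ has no atom and $\nu(x,\e)=n_1(x)$.

(a) By uniform continuity $n_1\to0$ at $-\infty$. Since $j=1$, it follows that $v_1F(x)\to\delta$ weakly. By \eqref{eq:trivial}, $\|v_1F(x)-\delta\|_0\lesssim\int_{-\infty}^xn_1$. It remains to note that $F(\{|v_1|\le1/2\})\le2n_1$.

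(b) In both cases $a(x_0)\ge1$ for some $x_0$. In the first case this is because $F(x_0)=\delta$. In the second, $a(+\infty)=1$ by Lemma~\ref{lem:cold} and (a), and $a$ is nonincreasing.

Now $a(x)=a(x_0)\exp(\int_x^{x_0}n_1)$ is bounded, so $n_1$ is integrable near $-\infty$. By (a), $a(-\infty)=1$. This forces $n_1=0$ on $(-\infty,x_0]$, where therefore $F=\delta$. We conclude with \eqref{eq:rigid}.
\end{proof}

\subsection{The hot end}

\begin{prop}\label{prop:hot}
There are $\theta_0,\eps_1,\beta>0$ with the following property. Let $F$ be a solution on $\R$ with fluxes $\Phi_\theta$, $0\le\theta\le\theta_0$, and $n_1(0)=\eps_0$. Then, for $x\ge0$,
\[
n_1(x)\ge\eps_1,\qquad\|F(x)-M_\theta^+\|_k\le C_ke^{-\beta x}.
\]
\end{prop}

\begin{proof}
\step{1}{The gas does not cool down again}
Suppose that no $\theta_0$ and $\eps_1$ give the lower bound. After translations, we find solutions $F_i$ with $\theta_i\to0$, and points $x_i>0$, such that
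\[
n_1[F_i(0)]=\eps_0,\qquad n_1[F_i]\le\eps_0\ \text{ on }[0,x_i],\qquad n_1[F_i(x_i)]\to0 .
\]
A limit $F$ given by Proposition~\ref{prop:compact} has fluxes $\Phi_0$ and $n_1(0)=\eps_0$. If $x_i$ has a bounded subsequence, $n_1$ vanishes somewhere. Otherwise $n_1\le\eps_0$ on $[0,\infty)$. Both contradict Lemma~\ref{lem:atom}(b).

\step{2}{Uniform convergence}
We claim that for each $\eps>0$ there are $X,\theta_1>0$ such that $\|F(x)-M_\theta^+\|_0\le\eps$ whenever $x\ge X$ and $\theta\le\theta_1$.

If not, take counterexamples $F_i$ with $x_i\to\infty$ and $\theta_i\to0$. A limit $F$ of $F_i(\cdot+x_i)$ has fluxes $\Phi_0$, and $n_1\ge\eps_1$ on all of $\R$. By Lemma~\ref{lem:basic}(c), Proposition~\ref{prop:regular} applies to $F$. By \eqref{eq:RH}, the only axisymmetric Maxwellian with fluxes $\Phi_0$ is $M_0^+$, because the other root has zero temperature. Thus $H[F]$ has the same limit at both ends, and $F\equiv M_0^+$. Proposition~\ref{prop:compact} now gives $\|F_i(x_i)-M_0^+\|_0\to0$, a contradiction.

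\step{3}{Exponential decay}
Let $\phi=F-M_\theta^+$, and let $k$ be the integer fixed in Section~\ref{sec:linear}. All five fluxes of $\phi$ vanish, and $v_1\partial_x\phi=\LLL\phi+Q(\phi,\phi)$. By \eqref{eq:Qstar} and Lemma~\ref{lem:basic}(b), for $r\le r_0$,
\[
\|Q(\phi,\phi)\|_*\lesssim\|\phi\|_k^2+\|\phi\|_1\|\la v\ra\phi\|_*
\lesssim\big(r^{1/2}+r^{-1/2}\|\phi\|_{k+1}\big)\|\phi\|_k .
\]
We have $\|\phi\|_{k+1}\lesssim\|\phi\|_0^{1/2}$. By Step~2, the factor in parentheses can therefore be made as small as we wish on $[X,\infty)$, by choosing $r$, and then $X$ and $\theta_0$.

Let $\zeta\in H^1(\R)$ vanish on $(-\infty,X]$. Apply Proposition~\ref{prop:linear} to $\zeta\phi$, with $S=\zeta Q(\phi,\phi)+\zeta'v_1\phi$. Since $\|v_1\phi\|_*\le\|\phi\|_k$, absorbing the quadratic term gives
\[
\|\zeta\phi\|_{\spp}\le C_*\|\zeta'\phi\|_{\spp}.
\]
Take $\gamma=1/(2C_*)$ and $\zeta(x)=\min\{1,(x-X)_+\}\min\{e^{\gamma x},e^{\gamma(2n-x)}\}$. We obtain $\|\zeta\phi\|_{\spp}\le\frac12\|\zeta\phi\|_{\spp}+C$. Letting $n\to\infty$,
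\[
\int_0^\infty e^{2\gamma x}\|\phi(x)\|_k^2\d x\lesssim1 .
\]
By H\"older continuity, $\|\phi(x)\|_k^4\lesssim\int_x^{x+1}\|\phi\|_k^2\lesssim e^{-2\gamma x}$. For any other weight $l$ we use $\|\phi\|_l\le\|\phi\|_0^{1/2}\|\phi\|_{2l}^{1/2}$.
\end{proof}

From now on we also require $\theta_0\le1/10$ and $\sqrt{3\theta_0}<\eps_0$. Since $n_1\ge|\rho-j|$, we have for $\theta\le\theta_0$
\begin{equation}\label{eq:ends}
n_1[M_\theta^-]<\eps_0<1<n_1[M_\theta^+].
\end{equation}
Every profile can thus be translated so that $n_1\le\eps_0$ on $(-\infty,0]$ and $n_1(0)=\eps_0$. This is the translation meant in both theorems. Lemma~\ref{lem:cold} and Proposition~\ref{prop:hot} give \eqref{eq:theo-uniform}. Together with Lemma~\ref{lem:atom}(a) and interpolation, they also give \eqref{eq:theo-decay}.

\subsection{Existence of profiles}

Fix $\theta\in[0,\theta_0]$. We first choose a number $d\in(0,1/4]$. If $\theta=0$, take $d=1/4$. If $\theta>0$, consider the relative entropy flux
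\[
\HH[F]=\int v_1\Big(F\log\frac F{M_\theta^-}-F+M_\theta^-\Big)\d v,
\]
which differs from $H[F]$ by an affine function of $\Phi[F]$. Take $d$ so small that $|\Phi-\Phi_\theta|\le d$ implies $jE-P^2\ge\theta$, and that for axisymmetric Maxwellians $M$,
\begin{equation}\label{eq:convex}
|\Phi[M]-\Phi_\theta|\le d,\quad n_1[M]\le\eps_0,\quad\HH[M]\le0\quad\Longrightarrow\quad M=M_\theta^- .
\end{equation}
This is possible. By \eqref{eq:RH} and \eqref{eq:ends}, the first two conditions give $M=e^pM_\theta^-$, where $p\in\operatorname{span}\{1,v_1,|v|^2\}$ has small coefficients. Then $\HH[M]=\frac12\int v_1p^2M_\theta^-$ up to cubic terms. This quadratic form is positive definite, because the speeds \eqref{eq:speeds} of $M_\theta^-$ are positive.

We use the following form of the Leray--Schauder principle \cite{GD}. Let $\CCC$ be a convex subset of a normed space, and let $\Omega$ be open in $\CCC$. Let $[0,1]\times\overline\Omega\to\CCC$ be a continuous homotopy with relatively compact range, starting from a constant map with value in $\Omega$. If it has no fixed point on $\partial\Omega$, then its final map has a fixed point.

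\step{1}{A compact map}
Let $I=[-L,L]$. In $C(I;(\MM_0,\|\cdot\|_{\mathrm w}))$, let $\CCC$ be the closed convex set of nonnegative axisymmetric $G$ such that $\sup_Im_k[G]\le R_k$ for $k=0$ and for all integers $k\ge k_0$. The constants are chosen below, large enough that $M_\theta^-\in\CCC$. Moments are continuous on $\CCC$. So the conditions
\begin{equation}\label{eq:Omega}
\sup_I|\Phi[G]-\Phi_\theta|<d,\qquad\sup_{[-L/2,0]}n_1[G]<\eps_0,\qquad\sup_I\|G\|_2<C_2+1
\end{equation}
define an open subset $\Omega$ of $\CCC$ containing $M_\theta^-$. Here $C_2$ is the constant of Proposition~\ref{prop:apriori}.

For $\kappa\in[0,1]$, $\lambda\in[0,\Lambda]$ and $G\in\overline\Omega$, let $F=\mathcal S_{\kappa,\lambda}G$ be given by Duhamel's formula for
\[
v_1\partial_xF+\kappa\,\nu[G]F=\kappa\,Q^+(G,G)
\]
with incoming data \eqref{eq:inflow}. Then $\mathcal S_{0,0}\equiv M_\theta^-$, and a value $\kappa>0$ amounts to replacing $L$ by $\kappa L$.

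The bounds \eqref{eq:basic}, \eqref{eq:kernel}, \eqref{eq:binomial} and Lemma~\ref{lem:basic}(a) hold for $G\in\overline\Omega$, since they need only axisymmetry and the bounds on $\Phi[G]$ and $\|G\|_2$. As in Lemma~\ref{lem:basic}(b), we get $F(x)(\{|v_1|\le r\})\lesssim r$ for small $r$. The Duhamel kernel is bounded away from $\{v_1=0\}$, so $m_0[F]\le C(1+L)=:R_0$. As in \eqref{eq:sup} with $\eta=1$,
\[
m_k[F]\le8^kR_0+C_k+Ck^{-1/3}R_k .
\]
Choosing $k_0$, and then each $R_k$, large, we see that $\mathcal S_{\kappa,\lambda}$ maps $\overline\Omega$ into $\CCC$.

The range is uniformly $\frac12$-H\"older in $x$, as in Lemma~\ref{lem:basic}(b), and so it is relatively compact. To check continuity in $(\kappa,\lambda,G)$, it is therefore enough to test $F(x)$ against continuous functions with compact support in $\{v_1\ne0\}$. On such a support the Duhamel kernels converge uniformly, and $Q^+(G,G)$ is weakly continuous in $G$. This proves continuity.

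\step{2}{A fixed point on the boundary}
A fixed point in $\overline\Omega$ with $\kappa>0$ is, after rescaling $x$, an admissible solution, because $\rho(0)\le j+n_1(0)\le3$.

If $\lambda=0$, this fixed point is $M_\theta^-$. For $\theta=0$, the boundary conditions give $W\le0$ at $-L$ and $W\ge0$ at $L$. So $W=0$, the measure $F(-L)$ equals $\delta$, and \eqref{eq:rigid} applies. For $\theta>0$, Proposition~\ref{prop:regular} applies by Lemma~\ref{lem:basic}(c). The boundary conditions give $\HH[F(-L)]\le0\le\HH[F(L)]$, so $F$ is a constant Maxwellian, equal to its incoming data.

If $\lambda=\Lambda$, there is no fixed point in $\overline\Omega$, because the incoming data at $L$ force $P>2$.

We now follow the path $(\kappa,\lambda):(0,0)\to(1,0)\to(1,\Lambda)$. The Leray--Schauder principle provides a fixed point on $\partial\Omega$, necessarily on the second segment. It is an admissible solution $F_L$ on $[-L,L]$. By Proposition~\ref{prop:apriori}, the last inequality of \eqref{eq:Omega} is strict for $F_L$. Hence
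\begin{equation}\label{eq:alternative}
|\Phi[F_L]-\Phi_\theta|=d,\qquad\text{or}\qquad n_1[F_L(x_L)]=\eps_0\ \text{ for some }x_L\in[-L/2,0].
\end{equation}
If the second alternative fails, put $x_L=0$.

\step{3}{The limit $L\to\infty$}
Along a sequence, $F_L(\cdot+x_L)$ converges to an admissible solution $F$ on $\R$. It satisfies $n_1\le\eps_0$ on a half-line $J$, which is either $(-\infty,0]$ or $[0,\infty)$. We claim that $\Phi[F]=\Phi_\theta$, and that $F\to M_\theta^-$ at the infinite end of $J$.

Suppose $\theta=0$. On $\{v_1<0\}$ we have $|w|^2\ge1+|v|^2$. Evaluating the fluxes at $-L$ therefore gives
\[
W[F_L]\le0,\qquad|\Phi[F_L]-\Phi_0|\lesssim|W[F_L]| .
\]
Both inequalities pass to $F$. By Lemma~\ref{lem:cold}, $n_1\to0$ along $J$. Hence $W[F]=0$, and the claim follows.

Suppose $\theta>0$. The bound of Proposition~\ref{prop:regular}(a) is uniform in $L$, and $\HH[F_L(x)]\le\HH[F_L(-L)]\le0$. By Proposition~\ref{prop:compact}, $\HH[F]\le0$ on $\R$. The claim follows from Proposition~\ref{prop:regular}(c) and \eqref{eq:convex}.

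In both cases $\Phi[F_L]\to\Phi_\theta$. So the second alternative of \eqref{eq:alternative} holds for large $L$, and $n_1[F(0)]=\eps_0$. By Proposition~\ref{prop:hot}, $F\to M_\theta^+$ at $+\infty$. In view of \eqref{eq:ends}, $J=(-\infty,0]$. Thus $F$ is a profile of temperature $\theta$.

\subsection{Structure of the infinitely strong shock}

Let $F$ be any profile of temperature $0$, translated as above. Write $F=a\delta+f$ with $f=\one_{w\ne0}F$. By Lemma~\ref{lem:atom}, $n_1>0$ everywhere and
\[
a(x)=\exp\Big(-\int_{-\infty}^xn_1\Big).
\]
With Proposition~\ref{prop:hot}, this shows that $a$ decreases strictly from $1$ to $0$. Since $Q^+(\delta,\delta)=0$, the pair $(a,f)$ solves \eqref{eq:Grad}. It remains to prove that $f$ is a function satisfying \eqref{eq:theo-sing}.

\step{1}{The upper bound}
We let $J$ increase to $\R$ in \eqref{eq:duhamel}, restricted to $\{w\ne0\}$. The boundary terms vanish, because $\|f\|_0\to0$ at $-\infty$ and $\nu\gtrsim\la v\ra$ for $v_1<0$. Thus
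\begin{equation}\label{eq:f}
f(x)=\int_\R\Gamma(x,y,v)\,Q^+(2a\delta+f,f)(y)\d y .
\end{equation}
Put $\xi(x)=\min\{1,e^{\beta x}\}$. For $\beta$ small we have
\begin{equation}\label{eq:weight}
\int_\R\Gamma(x,y,v)\,\xi(y)\la x-y\ra^{16}\d y\lesssim\xi(x).
\end{equation}
On $\Sigma_0$ this follows from Lemma~\ref{lem:basic}(a). Outside $\Sigma_0$ we have $v_1>r_0$, so only $y<x$ contributes. By Proposition~\ref{prop:hot} and Lemma~\ref{lem:basic}(c), $\nu\gtrsim\la v\ra$ on $[0,\infty)$. Hence
\[
\Gamma(x,y,v)\,\frac{\xi(y)}{\xi(x)}\lesssim e^{-c(x_+-y_+)}e^{-\beta(y_--x_-)}\le e^{-\min\{c,\beta\}(x-y)},
\]
which proves \eqref{eq:weight}.

By \eqref{eq:theo-decay}, \eqref{eq:trivial} and $Q(\delta,\delta)=0$, we have $\|f(x)\|_k+\|Q(x)\|_k\le C_k\xi(x)$. Lemma~\ref{lem:majorant} then gives measures $f_n^*$, with uniformly bounded moments, such that $f\le\xi f_n^*$ on $[n,n+1]$. Fix $x_0$ and let $g_0=\sum_n\la n-x_0\ra^{-2}f_n^*$. Define $g_i$ as in Lemma~\ref{lem:iteration}, with $\alpha=1$ and $b=0$. Since $a\le1$ and $\xi\le1$, \eqref{eq:f} and \eqref{eq:weight} give successively
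\[
f(x)\lesssim\xi(x)\la x-x_0\ra^{2^{i+1}}g_i,\qquad i=0,1,2,3 .
\]
At $x=x_0$, this shows that $f$ is a function and proves the upper bound.

\step{2}{The lower bound}
Fix $x$; constants may now depend on $x$ and $F$. On $\{v_1<0\}$, \eqref{eq:duhamel} gives
\[
f(y)\ge e^{-C(z-y)\la v\ra/|v_1|}f(z)\qquad\text{for }y\le z.
\]
Since $f(z)\to M_0^+$ in $L^1$ as $z\to+\infty$, the function $f(x)$ is positive almost everywhere on $\{v_1<0\}$. By the same inequality, there is $g\ge0$, positive almost everywhere on $\{v_1<0\}$, such that $f(y)\ge g$ for $y\in[x-2,x]$.

Let $U=\{v_1<0,\ |v|<10\}$ and $|w|\le1$. The points $z\in U$ with $|v_1-z_1|\le\frac45|v-z|$ form a set whose measure is bounded below. For each such $z$, the plane through $v$ orthogonal to $v-z$ contains a unit disc lying in $U$. By \eqref{eq:carleman}, $Q^+(\one_U,\one_U)\ge c$ on $\{|w|\le1\}$.

Let $U_\eps=U\cap\{g\ge\eps\}$. By \eqref{eq:coulomb},
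\[
Q^+(\one_U,\one_U)-Q^+(\one_{U_\eps},\one_{U_\eps})\le2Q^+(\one_{U\setminus U_\eps},\one_U)\lesssim|U\setminus U_\eps|^{2/3}.
\]
The right-hand side tends to $0$ with $\eps$. Therefore $Q^+(g,g)\gtrsim1$ on $\{|w|\le1\}$.

We have $\Gamma(y,y',v)\gtrsim1$ for $|w|\le3/4$ and $0<y-y'\le1$. So \eqref{eq:f} gives $f(y)\gtrsim1$ on $\{|w|\le3/4\}$ for $y\in[x-1,x]$. By \eqref{eq:carleman}, $Q^+(\delta,f(y))\gtrsim|w|^{-1}$ on $\{|w|\le1/2\}$. As $a>0$, a last use of \eqref{eq:f} gives $f(x)\gtrsim|w|^{-1}$ on that set. Theorem~\ref{theo:infinite} is proved.\qed

\subsection{The limit of infinite Mach number}

Only \eqref{eq:theo-limit} is left to prove. Let $F_n$ be translated profiles with $\theta_n\to0$. By Proposition~\ref{prop:compact}, a subsequence converges to a solution $F$ on $\R$ with fluxes $\Phi_0$. It satisfies $n_1\le\eps_0$ on $(-\infty,0]$ and $n_1(0)=\eps_0$. By Lemma~\ref{lem:cold} and Proposition~\ref{prop:hot}, $F$ is a profile of temperature $0$.

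By Lemma~\ref{lem:basic}(c), the second part of Proposition~\ref{prop:compact} applies. Thus \eqref{eq:theo-limit} holds with the supremum restricted to any interval $[-X,X]$.

For $x\ge X$, Proposition~\ref{prop:hot} gives
\[
\|F_n(x)-F(x)\|_k\le C_ke^{-\beta X}+\|M_{\theta_n}^+-M_0^+\|_k .
\]
For $x\le-X$, we use that $G=F_n(x)$ and $G=F(x)$ have $j=1$, so that
\[
\|G-\delta\|_{\mathrm w}\le2\,n_1[G],\qquad\|\one_{|w|\ge r}G\|_k\le C_k\,(n_1[G]/r)^{1/2}.
\]
By Lemma~\ref{lem:cold}, $n_1[G]\lesssim e^{-\beta X}+\theta_n^{1/6}$. Letting $n\to\infty$, and then $X\to\infty$, proves \eqref{eq:theo-limit} and Theorem~\ref{theo:limit}.\qed

\end{document}
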